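\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Tol}{Tol}
\DeclareMathOperator{\Ent}{Ent}

\title{Tolerant Closeness Testing of Structured Distributions\\
Is Nearly as Hard as Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a general lower bound for \emph{tolerant} $L_1$ closeness testing.
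It applies to every family of distributions with bounded densities, over any
domain. Given samples from two unknown distributions $p,q$ lying within distance
$\eta$ of a family $\cC$, the task is to decide whether $\|p-q\|_1\le\eta$ or
$\|p-q\|_1\ge\eps$. We show that, for any fixed $\eta>0$, this requires
$H^{1-o(1)}$ samples, where $H$ is the metric entropy of $\cC$ at scale $2\eps$.
Since $O(H/\eps^2)$ samples suffice to learn $\cC$ to error $O(\eps)$, no such
family has a tolerant tester that is polynomially cheaper than learning.
Bounds of this kind were known for particular families, notably discrete
distributions and Gaussians. Our theorem recovers them up to the $o(1)$ in the
exponent, and gives nearly optimal bounds for Ising models and Gaussian graphical
models on every graph. The proof extends the moment matching method to priors with
no product structure.
\end{abstract}

\section{Introduction}

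We consider the task of deciding, from independent samples, whether two unknown
distributions $p$ and $q$ are the same or are $\eps$-far in $L_1$ distance. When
$p$ and $q$ belong to a known family $\cC$, this often takes far fewer samples than
learning them. For constant $\eps$, distributions on $k$ points can be compared
with $\Theta(k^{2/3})$ samples~\cite{CDVV14}. Diakonikolas, Kane and
Nikishkin~\cite{DKN15} showed that $O(k^{4/5})$ samples suffice for any univariate
family whose densities essentially cross at most $k$ times. The corresponding
learning bound is linear in $k$ in both cases.

These results leave a basic question open: which property of an \emph{arbitrary}
family determines the cost of testing it? For learning there is a classical answer,
the metric entropy of the family~\cite{Yat85,YB99}. Testing bounds are mostly
obtained one family at a time, and families of the same entropy can have different
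exponents.

In this work we answer the question for the \emph{tolerant} version of the problem.
Here $p$ and $q$ need only be close to $\cC$, and the tester must accept when they
are close to each other. Such a guarantee is needed whenever the model is
approximate or the data contain a few outliers. Learning-based testers provide it
at no extra cost.

Informally, our main result (Theorem~\ref{thm:main}) is this:
\emph{for every family with bounded densities and metric entropy $H$, tolerant
closeness testing requires $H^{1-o(1)}$ samples. Hence learning both distributions
is nearly optimal.} We assume no convexity, symmetry or smoothness, and the bound
does not depend on the domain. The boundedness assumption cannot be omitted.

\subsection{Related and Prior Work}

\noindent{\bf Testing Structured Distributions}
The framework of~\cite{DKN15} was extended to discrete histograms in~\cite{DKN17}
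and to higher dimensions in~\cite{DKL24}. See~\cite{BDF26} for recent work on
general classes of distinguishers. The sub-learning testers
of~\cite{DKN15,DKN17,DKL24} are only guaranteed to accept when $p=q$.

\smallskip
\noindent{\bf Tolerant and Robust Testing}
Tolerant property testing was introduced in~\cite{PRR06}. For distributions on $k$
points, P.~Valiant~\cite{Val11} proved a lower bound of $k^{1-o(1)}$. Valiant and
Valiant~\cite{VV11} obtained the sharp bound $\Theta(k/\log k)$, and~\cite{CJKL22}
studied the dependence on the tolerance. Under contamination, testing the mean of
a $d$-dimensional Gaussian takes $\Omega(d)$ samples~\cite{DKS17}
(see~\cite{CHLLN23} for the finer picture), and testing its covariance takes
$\Omega(d^2)$ samples~\cite{DK21}. Each of these lower bounds uses independence
across bins or explicit Gaussian computations.

\smallskip
\noindent{\bf Comparison with Prior Work}
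Gerber and Polyanskiy~\cite{GP24} observed that, for several families, exact testing
costs about the square root of learning. Jia and Polyanskiy~\cite{JP25} set the goal
of describing testing complexity through metric entropy. They proved a square-root
lower bound for convex orthosymmetric Gaussian sequence models. A square root also
governs the related problem of deciding equality from simultaneous
messages~\cite{NS96,BK97}. We show that tolerance raises the exponent from $1/2$ to
$1$, for all bounded families.

Our samples are always i.i.d., so the adversary never sees the data. Lower bounds
against adversaries that do see the data can be transferred to this
setting~\cite{BV25}. That transfer loses a polynomial in the sample size, and so
does not give a near-linear bound.

\section{Our Results and Techniques}

\subsection{Basic Definitions}

Let $\cC$ be a family of distributions on a measurable space. Its \emph{metric
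entropy} $H(\cC,\eps)$ is the logarithm of the largest size of a subset with
pairwise $L_1$ distances at least $\eps$. The family is \emph{$B$-bounded} if there
is a probability measure $\mu$ with respect to which every $p\in\cC$ has a density
satisfying $\int(dp/d\mu)^2d\mu\le B$. This holds in particular if $p\le B\mu$ for
all $p\in\cC$.

Let $0<\eps\le1$ and $0<\eta\le\eps/100$. A \emph{tolerant closeness tester}
receives $n$ samples from each of two distributions $p,q$, each within $L_1$
distance $\eta$ of a member of $\cC$. With probability at least $2/3$, it must
accept if $\|p-q\|_1\le\eta$ and reject if $\|p-q\|_1\ge\eps$. We write
$\Tol(\cC,\eps,\eta)$ for the least $n\ge1$ for which such a tester exists.

An \emph{$\eta$-contamination} of $p$ is a distribution $(1-\eta)p+\eta r$, where
$r$ is an arbitrary distribution. This is Huber's model.

\subsection{Our Results}

\begin{theorem}[Main]\label{thm:main}
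For every $\gamma\in(0,1)$ there is a constant $C$ such that every $B$-bounded
family $\cC$ satisfies
\[
 (\eta/B)^{C}\,H(\cC,2\eps)^{1-\gamma}\;\le\;\Tol(\cC,\eps,\eta)\;\le\;
 O\!\left(\frac{1+H(\cC,\eps/100)}{\eps^2}\right).
\]
\end{theorem}

The upper bound is classical, and our contribution is the lower bound. It implies
that a $B$-bounded family with an $n$-sample tolerant tester can be learned to error
$7\eps$ from $(B/\eta)^{O_\gamma(1)}n^{1+\gamma}$ samples (see
Fact~\ref{fact:yat}). We derive it from the following statement, in which the
adversary may only add outliers.

\begin{theorem}\label{thm:huber}
For every $\gamma>0$ there is a constant $C$ with the following property. Let
$\mu,p_1,\dots,p_N$ be distributions with $p_v\le B\mu$ for all $v$, and let
$0<\eta\le1$. Suppose an algorithm receives $n\ge1$ samples from an arbitrary
$\eta$-contamination of $p_v$ and $n$ samples from one of $p_{v'}$. If for all
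$v,v'$ it decides whether $v=v'$ with probability at least $2/3$, then
\[ \log N\le(2B/\eta)^C\,n^{1+\gamma}. \]
\end{theorem}

A tester for $\cC$ also tests every subfamily. So the lower bound of
Theorem~\ref{thm:main} needs only a bounded \emph{packing} inside $\cC$. This gives
the following consequence, proved in Appendix~\ref{app:exp}.

\begin{corollary}\label{cor:exp}
Let $V\subseteq L_2(\mu)$ be a $k$-dimensional space of mean-zero functions with
$\|f\|_{L_q(\mu)}\le C_0\,q\,\|f\|_{L_2(\mu)}$ for all $f\in V$ and $q\ge2$. Let
$\cC_V$ consist of the distributions proportional to $e^f\mu$ with $f\in V$. There
is $\eps_0>0$, depending only on $C_0$, such that for fixed $\eps\le\eps_0$ and
fixed $\eta\le\eps/100$,
\[ k^{1-o(1)}\le\Tol(\cC_V,\eps,\eta)\le O(k). \]
\end{corollary}

By hypercontractivity, the moment condition holds with $C_0=1$ for polynomials of
degree at most two in independent signs or Gaussians. Table~\ref{tab} lists some of
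the resulting bounds. Its first row uses a packing by uniform distributions on
subsets of size $\lfloor k/2\rfloor$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
\bf Distribution Family & \bf Our lower bound & \bf Learning & \bf Previous work\\
\hline\hline
distributions over $[k]$ & $k^{1-o(1)}$ & $O(k)$ & $\Theta(k/\log k)$ \cite{VV11}\\\hline
$N(\theta,I_d)$ & $d^{1-o(1)}$ & $O(d)$ & $\Theta(d)$ \cite{DKS17}\\\hline
$N(0,\Sigma)$ in $\R^d$ & $d^{2-o(1)}$ & $O(d^2)$ & $\Theta(d^2)$ \cite{DK21}\\\hline
Gaussian graphical models on $G$ & $|E|^{1-o(1)}$ & $O(|E|)$ & --\\\hline
Ising models on $G$ & $|E|^{1-o(1)}$ & $O(|E|)$ & --\\\hline
\end{tabular}
\caption{Tolerant closeness testing for small fixed $\eps$ and $\eta$. Here $G$ is
any graph with edge set $E$ and no isolated vertex. A dash means that we know of no
earlier near-linear lower bound valid for all graphs.}\label{tab}
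\end{table}

We comment on the scope of Theorem~\ref{thm:main}. It is nearly tight when $B/\eta$
is subpolynomial in the entropy, up to the constant change of scale between its two
sides. It does not give the optimal dependence on $\eps$ or $\eta$. Some loss
relative to $H$ is unavoidable, by the first row of the table.

Some form of boundedness is necessary, as an equality protocol shows
(see~\cite{Amb96,BK97}). Take $2^{\Omega(s^2)}$ binary $s\times s$ matrices, any two
of which differ in at least a quarter of their entries. For each matrix, consider
the distribution that outputs a uniformly random row or column, together with its
position. These distributions are $1/2$-separated. Samples from two different
members conflict at a common entry with probability at least $1/8$, and samples from
the same member never do. So $O(1)$ samples suffice for tolerant testing.

It also matters that both distributions are unknown. The densities $1+\chi$ on
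$\{\pm1\}^d$, with $\chi$ a nonconstant parity, have entropy $\Theta(d)$. Identity
to a known member can be tested tolerantly by averaging its parity over $O(1)$
samples.

\subsection{Our Techniques}

The usual lower bound for tolerant testing draws the probabilities of the bins
independently, from one of two laws with matching moments. A general family has no
bins that can be varied independently. We have only a long list of distributions,
and the proof must supply the missing structure. It does so in three steps.

First we choose a prior on the list. We maximize its entropy minus twice the
information revealed by a large sample. The second-order optimality condition is a
Poincar\'e inequality. Iterating it shows that, along suitable paths of priors, the
acceptance probability of any tester responds only to a bounded number of cumulant
tensors. This takes the place of independence across bins.

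Second we imitate these tensors with very little mass. Let $\kappa_j$ be the $j$-th
cumulant tensor of the prior. We draw a random set of atoms and substitute it into
$j-1$ arguments of $\kappa_j$, obtaining a function $\phi$ of the last argument. The
joint cumulant of $j-1$ copies of the atoms with $\phi$ is exactly a multiple of
$\kappa_j$. The function $\phi$ is small, because the prior is hard to learn. So for
a large $\beta$, the nonnegative density $(1\pm\beta\phi)^2$ has mass $1+o(1)$ and
amplifies this cumulant by a factor of order $\beta$. The main technical work is to
prove a Poincar\'e inequality for these random measures too.

Third we cancel the many unwanted cumulants that this construction creates. We use
several independent copies with small weights. Cumulants add over copies, so they
depend on the weights only through power sums, and one power sum can be moved while
the others stay fixed. This lets us shrink the prior to its mean while a small
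contamination keeps all low-order cumulants constant. Two equal draws from the prior
and two independent draws have the same mean, so the tester cannot separate them.

\section{Algorithm for Tolerant Closeness Testing}\label{sec:alg}

We use the minimum distance estimator.

\begin{fact}[{\cite{Yat85}, \cite[Chapters 4--7]{DL01}}]\label{fact:yat}
Let $\mathcal N$ be a family of densities such that the sets $\{r>r'\}$, for
$r,r'\in\mathcal N$, form a class of VC dimension $d$. From $O((1+d)/\xi^2)$ samples
of an arbitrary $p$, one can select $\hat p\in\mathcal N$ such that
$\|\hat p-p\|_1\le3\inf_{r\in\mathcal N}\|r-p\|_1+\xi$ with probability at least
$9/10$. For finite $\mathcal N$ we have $d\le2\log_2|\mathcal N|$.
\end{fact}

Let $\mathcal N$ be a maximal $\eps/100$-separated subset of $\cC$, and let
$\xi=\eps/100$. The tester computes $\hat p,\hat q$ and accepts if
$\|\hat p-\hat q\|_1\le\eps/2$. With probability at least $4/5$, both estimates have
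error at most $0.07\eps$, and then the answer is correct. This proves the upper
bound in Theorem~\ref{thm:main}.

\section{Lower Bound for Tolerant Closeness Testing}

Fix $\gamma\in(0,1]$. We argue along a sequence of instances with a real parameter
$n\to\infty$, and set
\[ \lambda=n^{-\gamma},\qquad \ell=n/\lambda,\qquad m=n/\lambda^2,\qquad
   L=\lceil4/\gamma\rceil . \]
Two further parameters $B\ge1$ and $\delta\in(0,1]$ satisfy $B/\delta=n^{o(1)}$. We
write $a\lesssim b$ for $a\le n^{o(1)}b$. Asymptotic notation may depend on $\gamma$
and on fixed orders of derivatives, moments and polynomials. It is uniform over all
points and functions considered.

Until Section~\ref{ssec:final}, the domain $X$ is finite and $\mu$ is a distribution
of full support on it. No estimate will depend on $|X|$. A measure is a vector in
$\R_{\ge0}^X$, and $e_x$ is the unit mass at $x$. We write $\E_x$ for the average
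over a point $x$, or a tuple $x$ of independent points, drawn from $\mu$. For $f$ on
$X^r$ we put $\|f\|^2=\E_xf(x)^2$. The pairing $\langle\cdot,\cdot\rangle$ of
tensors is unweighted. For a random measure $Z$, the tensor $\kappa_j(Z)$ has as its
$(x_1,\dots,x_j)$ entry the joint cumulant of $Z(x_1),\dots,Z(x_j)$.

For a measure $\rho$, let $\Poi(\rho)$ be a vector of independent Poisson counts with
means $\rho(x)$. If $\rho$ is random, we draw $\rho$ first. We write $Z\approx Z'$ if
the laws of $\Poi(nZ)$ and $\Poi(nZ')$ have total variation distance $o(1)$. This
relation is preserved when an independent random measure is added to both sides.

\subsection{Choosing the Prior}

\begin{definition}
A random measure $\Lambda$ with finitely many values is \emph{opaque} if, for
$S\sim\Poi(m\Lambda)$ and every function $\Theta$ of polynomial growth,
\[ \Var\big(\E[\Theta(S)\mid\Lambda]\big)\le\E\big[\Var(\Theta(S)\mid\Lambda)\big]. \]
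\end{definition}

Every sufficiently long list carries a spread-out opaque prior. The link between
second derivatives of entropy and maximal correlation used here is familiar in
information theory; see~\cite{AGKN13}.

\begin{lemma}\label{lem:prior}
Let $p_1,\dots,p_N\le B\mu$ be distributions, with $\log N=n^{1+3\gamma}$. There is a
distribution $\pi$ on $[N]$ with $\max_v\pi(v)=o(1)$ such that, for $v\sim\pi$, the
random measures $(p_v,p_v)$, $(p_v,0)$ and $(0,p_v)$ on $X\times\{1,2\}$ are opaque.
\end{lemma}

\begin{proof}
Let $S\sim\Poi(2mp_v)$. Choose $\pi$ to maximize $\Ent(v)-2I(v:S)$, where $\Ent$ is
Shannon entropy. Every prior has
$I(v:S)\le2m\max_v\mathrm{KL}(p_v\|\mu)\le2m\log B$. Comparing with the uniform prior,
\[ \Ent(v)\ge\log N-4m\log B=(1-o(1))\log N. \]
Since $\Ent(v)\le\log2+(1-\max\pi)\log N$, we get $\max\pi=o(1)$.

Let $f(v)$ have mean zero, and perturb $\pi$ to $(1+tf)\pi$. The law of $S$ is
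multiplied by $1+t\,\E[f\mid S]$, and $\Ent(S\mid v)$ is affine in $t$. So the second
derivative of the objective at $t=0$ is $-\E f^2+2\E[\E[f\mid S]^2]$, and this must
be at most $0$. Take $f=\E[\Theta\mid v]-\E\Theta$. Then
\[ \E f^2=\E\big[\E[f\mid S]\,(\Theta-\E\Theta)\big]
   \le\big(\tfrac12\E f^2\cdot\Var\Theta\big)^{1/2}. \]
Thus $2\E f^2\le\Var\Theta=\E f^2+\E\Var(\Theta\mid v)$, which is the required
inequality for functions of $S$.

A sample at rate $m$ from any of the three measures can be generated from $S$: send
each point to a random side, and discard one side if necessary. Averaging a statistic
over this randomness preserves its mean given $v$ and does not increase its variance
given $v$. The lemma follows.
\end{proof}

The core of the lower bound is that a small contamination makes an opaque measure
indistinguishable from its mean.

\begin{theorem}\label{thm:mask}
Let $\Lambda\le B\mu$ be opaque. There are random measures $M_0,M_1$, independent of
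$\Lambda$ and of expected mass $O(\delta)$, such that
$\Lambda+M_1\approx\E\Lambda+M_0$.
\end{theorem}

We fix such a $\Lambda$ and prove this in
Sections~\ref{ssec:test}--\ref{ssec:mask}.

\subsection{Test Functions}\label{ssec:test}

We need some standard facts about Poisson vectors. Write
$D_x\Theta(S)=\Theta(S+e_x)-\Theta(S)$.

\begin{fact}[{\cite[Chapters 4, 12, 18, 19]{LP17}}]\label{fact:poi}
Let $S\sim\Poi(\rho)$ on a finite set, and let $\Theta$ have polynomial growth.
\begin{enumerate}
\item[(a)] $\partial\E\Theta(S)/\partial\rho(x)=\E D_x\Theta(S)$, and
$\E[S(x)\Theta(S)]=\rho(x)\,\E\Theta(S+e_x)$.
\item[(b)] $\displaystyle\Var\Theta=\sum_{k\ge1}\frac1{k!}\sum_{x_1,\dots,x_k}
\rho(x_1)\cdots\rho(x_k)\,(\E D_{x_1}\cdots D_{x_k}\Theta)^2
\le\sum_x\rho(x)\,\E(D_x\Theta)^2.$
\item[(c)] Let $f$ be a symmetric function of $r$ points. Its Wiener--It\^o integral
$I_r(f)$ is a polynomial in $S$ that is orthogonal to all polynomials of degree less
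than $r$. We have $I_0(f)=f$, $D_xI_r(f)=rI_{r-1}(f(\cdot,x))$, and
\[ \E[S(x_1)\cdots S(x_r)\,I_r(f)]=r!\,f(x_1,\dots,x_r)\,\rho(x_1)\cdots\rho(x_r). \]
\item[(d)] The moment $\E\prod_iI_{r_i}(f_i)$ is a sum over partitions of all the
argument slots into blocks of size at least two, no block containing two slots of the
same factor. The term of a partition is $\prod_if_i$, with the arguments in each block
set equal and summed against $\rho$.
\end{enumerate}
\end{fact}

Our contaminations contain atoms, and so produce repeated sample points. To hide
these we always add a background $W=\frac1n\Poi(\delta n\mu)$, of expected mass
$\delta$. A \emph{test function} is a function on measures of the form
\[ F(z)=\E\,T\big(\Poi(n(z+W))\big),\qquad T:\Z_{\ge0}^X\to[-1,1]. \]
If $F$ is a test function, then so is $\partial_xF/(2n)$, by Fact~\ref{fact:poi}(a).
So is $z\mapsto\E F(z+U)$, for any random measure $U$.

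We measure derivatives in a norm that also counts repeated coordinates. For a smooth
function $R$ on measures, put $[R]_0=|R|$, and for $k\ge1$ put
\[ [R]_k^2=\sum_{d=1}^k\ \sum_{\substack{k_1+\dots+k_d=k\\k_i\ge1}}
 n^{d-2k}\,\E_x\big(\partial_{x_1}^{k_1}\cdots\partial_{x_d}^{k_d}R\big)^2 . \]
This is a function of the point $z$ where the derivatives are taken. In particular,
for $s\ge1$ and $t\ge0$,
\begin{equation}\label{eq:norms}
 \|\nabla^tR\|^2\le n^t[R]_t^2,\qquad
 \E_x\|\nabla^t\partial_x^sR\|^2\le n^{2s+t-1}[R]_{s+t}^2 .
\end{equation}

\begin{lemma}\label{lem:test}
Every test function satisfies $[F]_k(z)\lesssim1$ for all $z\ge0$.
\end{lemma}

\begin{proof}
Each atom of $W$ is sampled $\Poi(1)$ times. Hence $\Poi(nW)$ has the law of
$\sum_{i\ge1}iS_i$, where the $S_i\sim\Poi(\delta n\mu/(e\,i!))$ are independent. Let
$D_{x,i}$ be the difference operator that adds $i$ copies of $x$. Apply
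Fact~\ref{fact:poi}(b) to $\E[T\mid S_1,\dots,S_k]$, which has variance at most $1$.
For $1\le d\le k$ and $i_1,\dots,i_d\le k$, this gives
\[ \E_x\big(\E D_{x_1,i_1}\cdots D_{x_d,i_d}T\big)^2=O\big((\delta n)^{-d}\big). \]
Now $\partial_{x_1}^{k_1}\cdots\partial_{x_d}^{k_d}F
=n^k\,\E D_{x_1}^{k_1}\cdots D_{x_d}^{k_d}T$, and
$D_x^s=\sum_{i=1}^s(-1)^{s-i}\binom siD_{x,i}$ for $s\ge1$. Therefore
$[F]_k^2=O(\delta^{-k})$.
\end{proof}

\subsection{A Cumulant Expansion}

We next give a condition under which a test function responds only to the first $L$
cumulants of a random measure. Expansions of this form are classical for sums of
independent variables~\cite{Bar86}. Iterated Poincar\'e inequalities are used in a
similar spirit in~\cite{Fat21}.

Call $R$ \emph{$A$-tame} if $R(z)=bF(az)+P(z)$, where $F$ is a test function,
$a\in[0,1]$, $|b|\le n^A$, and $P$ is a polynomial of degree at most $A$ whose value
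and partial derivatives at $0$ are at most $n^A$ in absolute value.

\begin{definition}
A random measure $Z$ is \emph{concentrated} if $\E\|Z\|_1^q\lesssim1$ for every $q$,
and for every $A$ there is $k_0$ such that all $A$-tame $R$ satisfy
\begin{equation}\label{eq:conc}
 \Var R(Z)\lesssim\sum_{k=1}^{k_0}\lambda^k\,\E[R]_k^2(Z)+n^{-A}.
\end{equation}
\end{definition}

Let $Z$ be concentrated, and let $G(z)=F(az)$ with $F,a$ as above. For $r\ge0$ there
is a unique polynomial $P$ of degree less than $r$ with $\E\nabla^i(G-P)(Z)=0$ for all
$0\le i<r$. Indeed, its coefficients solve the triangular system
\[ \nabla^iP(0)=\E\nabla^iG(Z)-\sum_{t\ge1}\frac1{t!}\nabla^{i+t}P(0)[\E Z^{\otimes t}]. \]
We call $R=G-P$ a \emph{remainder of order $r$}. By the system, the entries of each
$\nabla^iP(0)$ have size $\lesssim n^r$. So $R$ and its partial derivatives of any
fixed order are $A$-tame for a constant $A$.

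\begin{lemma}\label{lem:rem}
If $Z$ is concentrated, every remainder $R$ of order $r$ satisfies
$\E[R]_k^2(Z)\lesssim\lambda^{r-k}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
For $k\ge r$ the polynomial does not contribute, and Lemma~\ref{lem:test} applies. For
$k<r$, each derivative $\partial_{x_1}^{k_1}\cdots\partial_{x_d}^{k_d}R(Z)$ of order
$k$ has mean zero, so \eqref{eq:conc} bounds its second moment. Take $A\ge r$ large
enough, multiply by $n^{d-2k}$, average over $x$, and sum over $(k_1,\dots,k_d)$. We
obtain
\[ \E[R]_k^2\lesssim\sum_{i=1}^{k_0}\lambda^i\,\E[R]_{k+i}^2+\lambda^r . \]
The lemma follows by downward induction on $k$.
\end{proof}

\begin{definition}
A concentrated random measure $Z$ is \emph{regular} if every remainder $R$ of order
$L$ satisfies $|\E[Z(x)R(Z)]|\lesssim\lambda^{L/2}\mu(x)$ for all $x$.
\end{definition}

\begin{lemma}\label{lem:exp}
If $Z$ is regular, then uniformly over test functions $F$ and $a\in[0,1]$,
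\[ \frac d{da}\E F(aZ)=\sum_{j=1}^L\frac1{j!}
 \Big\langle\frac d{da}\kappa_j(aZ),\ \E(\nabla^jF)(aZ)\Big\rangle+o(1). \]
\end{lemma}

\begin{proof}
Every polynomial $P$ of degree less than $L$ satisfies
\[ \E[Z(x)P(Z)]=\sum_{j=1}^L\frac1{(j-1)!}
   \big\langle\kappa_j(Z)(x,\cdot),\ \E\nabla^{j-1}P(Z)\big\rangle . \]
For a monomial, this is the moment--cumulant formula, grouped by the block containing
$Z(x)$. The left side of the lemma equals $\sum_x\E[Z(x)(\partial_xF)(aZ)]$. For each
$x$, write $(\partial_xF)(az)=P_x(z)+2nR_x(z)$, where $R_x$ is a remainder of order
$L$. For $j\le L$ we have
$\E\nabla^{j-1}P_x(Z)=a^{j-1}\E(\nabla^{j-1}\partial_xF)(aZ)$. Since
$\kappa_j(aZ)=a^j\kappa_j(Z)$, the polynomials give the stated sum. By regularity, the
remainders contribute $\lesssim n\lambda^{L/2}\le1/n$ in total.
\end{proof}

\subsection{The Cumulants of an Opaque Measure}

\begin{lemma}\label{lem:opaque}
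The measure $\Lambda$ is regular. Moreover, every polynomial $P$ satisfies
\begin{equation}\label{eq:poly}
 \Var P(\Lambda)\le\sum_{k\ge1}(B/m)^k\,\E\|\nabla^kP(\Lambda)\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $R(z)=bF(az)+P(z)$. There is a $\Theta$ of polynomial growth with
$\E\Theta(\Poi(mz))=R(z)$ for all $z\ge0$: use thinning for the first term and falling
factorials for the second. Opacity and Fact~\ref{fact:poi}(a,b) give
\[ \Var R(\Lambda)\le\E\sum_{k\ge1}\frac1{k!\,m^k}\sum_{x\in X^k}
 \Lambda(x_1)\cdots\Lambda(x_k)
 \big(\partial_{x_1}\cdots\partial_{x_k}R(\Lambda)\big)^2 . \]
The $k$-th term is at most $(B/m)^k\E\|\nabla^kR\|^2$, which proves \eqref{eq:poly}. By
\eqref{eq:norms}, it is also $\lesssim\lambda^k\E[R]_k^2$.

Suppose $R$ is $A$-tame and $k_0\ge A$. The terms with $k>k_0$ involve only $bF(az)$.
For this function, the same series with $n$ in place of $m$ is the variance of a
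statistic bounded by $|b|$. So these terms sum to at most $b^2(n/m)^{k_0}$, which is
below $n^{-A}$ for large $k_0$. As $\|\Lambda\|_1\le B$, the measure $\Lambda$ is
concentrated. Regularity follows from $\Lambda\le B\mu$ and Lemma~\ref{lem:rem}.
\end{proof}

Define the normalized cumulants
$K_j(x_1,\dots,x_j)=\kappa_j(\Lambda)(x_1,\dots,x_j)/\prod_i\mu(x_i)$.

\begin{lemma}\label{lem:flat}
Let $a+b+s=j$, where either $s\ge1$ or both $a,b\ge1$. For every $y\in X^s$, the
bilinear form $(f,g)\mapsto\E_{x,x'}[f(x)g(x')K_j(x,x',y)]$ on
$L_2(\mu^a)\times L_2(\mu^b)$ has norm $\lesssim m^{-(a+b)/2}$. In particular,
$\|K_j\|\lesssim m^{-(j-1)/2}$.
\end{lemma}

\begin{proof}
We use Appell polynomials and their diagram formula~\cite{GS86}. Let
$\psi(u)=\log\E e^{\langle u,\Lambda\rangle}$, and define
\[ Q_f(z)=\sum_{x\in X^a}f(x)\,
 \frac{\partial^a}{\partial u_{x_1}\cdots\partial u_{x_a}}
 e^{\langle u,z\rangle-\psi(u)}\Big|_{u=0}. \]
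This polynomial has degree at most $a$, and $\nabla^aQ_f$ is $a!$ times the
symmetrization of $f$. Also $\E\nabla^iQ_f(\Lambda)=0$ for $i<a$, because
$\E[u^{\otimes i}e^{\langle u,\Lambda\rangle-\psi(u)}]=u^{\otimes i}$. Applying
\eqref{eq:poly} entrywise, by downward induction on $i$, gives
$\E\|\nabla^iQ_f(\Lambda)\|^2\lesssim m^{i-a}\|f\|^2$. The same holds for $Q_g$. By
Cauchy--Schwarz and $\Lambda\le B\mu$,
\[ \Big|\E\Big[Q_f(\Lambda)Q_g(\Lambda)\prod_{i=1}^s\frac{\Lambda(y_i)}{\mu(y_i)}\Big]\Big|
 \lesssim m^{-(a+b)/2}\|f\|\,\|g\| . \]

We compute this expectation by differentiating
$\exp(\psi(u+u'+u'')-\psi(u)-\psi(u'))$ at zero. It is the bilinear form with kernel
$\sum_{\mathcal P}\prod_{I\in\mathcal P}K_{|I|}$. Here $\mathcal P$ ranges over the
partitions of the $j$ arguments with no block contained in $x$ and no block contained
in $x'$. The one-block partition is among them and gives $K_j$. Every block of any
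other such partition satisfies the hypothesis of the lemma with a smaller $j$. Norms
multiply under tensor products, so by induction on $j$ each of these other terms has
norm $\lesssim m^{-(a+b)/2}$. Subtracting them proves the first statement. For the
second, take $b=0$ and $s=1$, and average over $y$.
\end{proof}

The next lemma bounds contractions of these tensors. Its proof writes a contraction as
a product of operators, as in~\cite{MS12}.

\begin{lemma}\label{lem:net}
Consider an ordered product of a fixed number of copies of $K_j$. Each argument is
either a fixed point or one of $t$ variables. Every variable occurs in at least two
factors, and at most once in each. Call a factor \emph{exceptional} if all its
arguments are variables making their first appearance, or all are variables making
their last appearance. If $e$ factors are exceptional, the $\mu$-average of the product
over the variables has absolute value $\lesssim m^{e/2-t}$.
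\end{lemma}

\begin{proof}
Process the factors in order, starting from the constant $1$. We maintain a function of
the variables that have appeared and will appear again. At each step we multiply by the
next factor and average over the $a$ variables that appear in it for the last time. The
result depends also on the $b$ variables that appear in it for the first time. All other
variables act as parameters. By Lemma~\ref{lem:flat}, this step has norm
$\lesssim m^{-(a+b)/2}$ between the $L_2$ spaces, with an extra factor $m^{1/2}$ if the
factor is exceptional. Each variable has one first and one last appearance, so
multiplying these norms gives the bound.
\end{proof}

\subsection{Amplifying a Cumulant}

Set $\beta=\delta^{-L}\log n$, and note that $\beta\lesssim1$.

\begin{proposition}\label{prop:amp}
For each $2\le j\le L$ there are regular random measures $Z_{j,1},\dots,Z_{j,2j+2}$ of
expected mass $O(1)$, and constants $w_{j,\alpha}$ depending only on $j$ and $\alpha$,
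such that
\[ \sum_\alpha w_{j,\alpha}\,\kappa_j(Z_{j,\alpha})=\beta\,\kappa_j(\Lambda). \]
\end{proposition}

\begin{proof}
Let $\Xi\sim\Poi(\ell\mu)$, and let $\phi(y)=I_{j-1}(K_j(\cdot,y))$, the integral being
taken with respect to $\Xi$. For $\theta\in[0,1]$ and $\sigma=\pm1$, define the
nonnegative measure
\[ Z^{\theta,\sigma}(y)=\Xi(y)/\ell+\theta\,(1+\sigma\beta\phi(y))^2\mu(y). \]
Since $\phi(y)$ is orthogonal to polynomials of degree less than $j-1$, the joint
cumulant of $\Xi(x_1)/\ell,\dots,\Xi(x_{j-1})/\ell$ and $\phi(y)\mu(y)$ equals the
expectation of their product. By Fact~\ref{fact:poi}(c), this is
$(j-1)!\,\kappa_j(\Lambda)(x,y)$.

The tensor $\kappa_j(Z^{\theta,+})-\kappa_j(Z^{\theta,-})$ is a polynomial in $\theta$
of degree at most $j$. By multilinearity and the identity
$(1+\beta\phi)^2-(1-\beta\phi)^2=4\beta\phi$, its linear coefficient is
$4\,j!\,\beta\,\kappa_j(\Lambda)$. That coefficient is a fixed linear combination of the
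values at $\theta=0,1/j,\dots,1$. This gives the identity in the proposition.

It remains to bound the mass of $Z=Z^{\theta,\sigma}$ and to prove that it is regular.
Put
\[ J(x,y)=D_x\phi(y)=(j-1)\,I_{j-2}(K_j(\cdot,x,y)). \]
Adding a point $x$ to $\Xi$ changes $Z$ by $\Delta_x=e_x/\ell+c_x\mu$, where
\[ c_x(y)=\theta\big(2\sigma\beta J(x,y)+2\beta^2\phi(y)J(x,y)+\beta^2J(x,y)^2\big). \]
Let $\|c\|_\op$ be the norm of the operator on $L_2(\mu)$ with kernel $c_x(y)$.

\begin{claim}\label{clm:mom}
For every fixed integer $q\ge1$ and all $x,y$,
\[ \E\phi(y)^{2q}\lesssim\lambda,\qquad\E\|c_x\|^{2q}\lesssim m^{-q},\qquad
   \E\|c\|_\op^{2q}\lesssim m^{1-2q}. \]
\end{claim}

\begin{proof}
We expand each moment by Fact~\ref{fact:poi}(d) and apply Lemma~\ref{lem:net} to each
term. Every block of the partition brings a factor $\ell$ and one variable, for a net
factor of $\ell/m=\lambda$. In $\E\phi(y)^{2q}$ there is at least one block. No factor is
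exceptional, since each has the fixed argument $y$. This proves the first bound.

For the other two, it suffices to treat separately each of the three kernels
\[ h(x,y)=J(x,y),\qquad h(x,y)=\phi(y)J(x,y),\qquad h(x,y)=J(x,y)^2 . \]
In a product $h(x,y)h(x',y)$, we list the factors containing $x$ first, then any factors
$\phi(y)$, and then the factors containing $x'$.

We have $\|h(x,\cdot)\|^{2q}=\E_{y_1,\dots,y_q}\prod_ih(x,y_i)h(x,y_i)$. Each $J$ has the
fixed argument $x$, and each $\phi(y_i)$ lies between two factors containing $y_i$. So no
factor is exceptional, and the $q$ variables $y_i$ give $m^{-q}$.

Finally, with $x_{q+1}=x_1$,
\[ \|h\|_\op^{2q}\le\operatorname{tr}(hh^*)^q
   =\E_{x,y}\prod_{i=1}^qh(x_i,y_i)\,h(x_{i+1},y_i). \]
Consecutive factors share a variable, so only the first and the last can be exceptional.
With the $2q$ variables $x_i,y_i$, this gives $m^{1-2q}$.
\end{proof}

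The first bound of the claim gives $\E\|Z\|_1\le2+o(1)$, and $\E\|Z\|_1^q\lesssim1$ for
every $q$. Call $(\Xi,x)$ \emph{good} if $\|c_x\|^2\le1/\ell$ and $\|c\|_\op\le1/\ell$.
By the claim and Markov's inequality, for each $x$ this fails with probability smaller
than any fixed power of $1/n$. Let $\tilde c_x=c_x$ if $(\Xi,x)$ is good, and
$\tilde c_x=0$ otherwise. Then $\|\tilde c_x\|^2\le1/\ell$ and
$\|\tilde c\|_\op\le1/\ell$ always.

\begin{claim}\label{clm:taylor}
For every $A$ there is $k_0$ such that, for all $A$-tame $R$ and all $x$,
\[ R(Z+\Delta_x)=\sum_{s+t\le k_0}\frac{U_{s,t}(x)}{s!\,t!}+\mathrm{err}_x,\qquad
 U_{s,t}(x)=\ell^{-s}\big\langle\nabla^t\partial_x^sR(Z),(\tilde c_x\mu)^{\otimes t}\big\rangle, \]
where $\E\,\mathrm{err}_x^2\lesssim n^{-A}/\ell$.
\end{claim}

\begin{proof}
Apply Taylor's theorem to order $k_0\ge A$ on the segment from $Z$ to $Z+\Delta_x$, which
consists of nonnegative measures. Only the part $bF(az)$ of $R$ enters the error. Since
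$\partial_x^sF/(2n)^s$ is a test function, Lemma~\ref{lem:test} gives
$\|\nabla^t\partial_x^sF\|\lesssim n^{s+t/2}$ on this segment. So the error is
\[ \lesssim n^A\big(n/\ell+\sqrt n\,\|c_x\|\big)^{k_0+1}. \]
By Claim~\ref{clm:mom}, its second moment is $\lesssim n^{2A}\lambda^{2k_0+2}$, which is
small enough for large $k_0$.

The partial derivatives of $R$ at $Z$ of order at most $k_0$ are bounded by
$n^{O(1)}(1+\|Z\|_1)^A$, and $\|c_x\mu\|_1\le\|c_x\|$. So each Taylor term has fourth
moment at most $n^{O(1)}$. By Cauchy--Schwarz, replacing $c_x$ by $\tilde c_x$ changes it,
in mean square, by less than any fixed power of $1/n$.
\end{proof}

We can now show that $Z$ is concentrated. By Fact~\ref{fact:poi}(b) and
Claim~\ref{clm:taylor},
\[ \Var R(Z)\le\ell\,\E\,\E_x\big(R(Z+\Delta_x)-R(Z)\big)^2
 \lesssim\sum_{1\le s+t\le k_0}\ell\,\E\,\E_xU_{s,t}(x)^2+n^{-A}. \]
Cauchy--Schwarz gives
\begin{equation}\label{eq:U}
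 U_{s,t}(x)^2\le\ell^{-2s-t}\,\|\nabla^t\partial_x^sR(Z)\|^2 .
\end{equation}
If $s\ge1$, then \eqref{eq:U} and \eqref{eq:norms} yield
\[ \ell\,\E_xU_{s,t}(x)^2\le\lambda^{2s+t-1}[R]_{s+t}^2\le\lambda^{s+t}[R]_{s+t}^2 . \]
If $s=0$, consider the positive semidefinite kernel
$\Gamma(x,x')=\E_y[\tilde c_x(y)\tilde c_{x'}(y)]$. Its operator norm is at most
$\ell^{-2}$ and its diagonal is at most $\ell^{-1}$. By Schur's inequality for entrywise
products, the kernel $\Gamma(x,x')^t$ has operator norm at most $\ell^{-t-1}$. This is the
Gram kernel of the functions $\tilde c_x^{\otimes t}$, so
\[ \ell\,\E_xU_{0,t}(x)^2\le\ell^{-t}\|\nabla^tR\|^2\le\lambda^t[R]_t^2 . \]
This proves \eqref{eq:conc}.

To prove regularity, let $R$ be a remainder of order $L$, and fix $x$. By
Fact~\ref{fact:poi}(a),
\[ \E[Z(x)R(Z)]=\mu(x)\Big(\E R(Z+\Delta_x)
   +\theta\,\E\big[(1+\sigma\beta\phi(x))^2R(Z)\big]\Big). \]
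The second expectation has size $\lesssim\lambda^{L/2}$, by Cauchy--Schwarz,
Claim~\ref{clm:mom} and Lemma~\ref{lem:rem}. For the first, note that $\partial_x^sR$ is a
remainder of order $\max\{L-s,0\}$ multiplied by a scalar of size at most $(2n)^s$. So
\eqref{eq:U}, \eqref{eq:norms} and Lemma~\ref{lem:rem} give
\[ \E U_{s,t}(x)^2\lesssim\ell^{-2s-t}\,n^{2s+t}\,\lambda^{L-s-t}\le\lambda^L . \]
Claim~\ref{clm:taylor}, with $A\ge L$ large enough, now gives
$|\E R(Z+\Delta_x)|\lesssim\lambda^{L/2}$. This completes the proof of
Proposition~\ref{prop:amp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mask}}\label{ssec:mask}

For each $(j,\alpha)$, take $L$ copies $Z_{j,\alpha,1},\dots,Z_{j,\alpha,L}$ of
$Z_{j,\alpha}$. All copies are independent of each other and of $\Lambda$ and $W$.

The map $b\mapsto(\sum_ib_i^k)_{k=1}^L$ on $\R^L$ has an invertible Jacobian at the point
$b^*_i=i/(L+1)$, by the Vandermonde determinant. Also $1/(\beta\delta^j)\le1/\log n$. So
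for large $n$, the inverse function theorem gives smooth paths
$b_{j,\alpha}:[0,1]\to(0,1)^L$, with derivatives of size $O(1)$, such that for
$1\le k\le L$,
\[ \sum_ib_{j,\alpha,i}(u)^k=\sum_i(b_i^*)^k
   -\mathbf 1[k=j]\,\frac{w_{j,\alpha}\,u^j}{\beta\delta^j}. \]
Define
\[ Y_u=\delta\sum_{j,\alpha,i}b_{j,\alpha,i}(u)\,Z_{j,\alpha,i},\qquad
   \Lambda_u=(1-u)\,\E\Lambda+u\Lambda+Y_u . \]
The mean of $\Lambda_u$ does not depend on $u$. For $2\le k\le L$, additivity of cumulants
and Proposition~\ref{prop:amp} give
\[ \kappa_k(\Lambda_u)-\kappa_k(\Lambda_0)
 =u^k\kappa_k(\Lambda)-\frac{u^k}\beta\sum_\alpha w_{k,\alpha}\,\kappa_k(Z_{k,\alpha})=0 . \]

Let $F$ be a test function, and differentiate $\E F(\Lambda_u)$ by the chain rule. There
are $O(1)$ random summands, each a regular measure times a weight in $[0,1]$. For each of
them, averaging $F$ over the other summands gives a test function, to which
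Lemma~\ref{lem:exp} applies. The deterministic summand contributes only a first-order
term. Adding up,
\[ \frac d{du}\E F(\Lambda_u)=\sum_{k=1}^L\frac1{k!}
 \Big\langle\frac d{du}\kappa_k(\Lambda_u),\ \E\nabla^kF(\Lambda_u)\Big\rangle+o(1)=o(1), \]
uniformly in $F$ and $u$. So every $[-1,1]$-valued statistic has the same expectation, up
to $o(1)$, on $\Poi(n(\Lambda_0+W))$ and on $\Poi(n(\Lambda_1+W))$. The measures
$M_0=Y_0+W$ and $M_1=Y_1+W$ have expected mass $O(\delta)$, and the theorem follows. \qed

\subsection{Proof of the Main Lower Bound}\label{ssec:final}

\begin{proof}[Proof of Theorem~\ref{thm:huber}]
It suffices to prove the theorem with exponent $1+3\gamma$, for $\gamma\in(0,1]$. Suppose
it fails. Then for every integer $C$ there is an instance with a successful $n_0$-sample
algorithm and $\log N>(2B/\eta)^Cn_0^{1+3\gamma}$. Put $n=(\log N)^{1/(1+3\gamma)}$, so
that $n\ge(2B/\eta)^{C/4}n_0$. As $C\to\infty$, we have $n\to\infty$, $n_0=o(n)$ and
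$B/\eta=n^{o(1)}$. With $\delta=\eta/\log n$, the conventions of this section are
satisfied.

Assume first that the domain is finite, and discard points of $\mu$-mass zero. Draw
$v,v',v''$ independently from the prior of Lemma~\ref{lem:prior}, and put
\[ \Lambda^1=(p_v,p_v),\qquad\Lambda^2=(p_{v'},0),\qquad\Lambda^3=(0,p_{v''}). \]
These measures are opaque and are at most $2B$ times the distribution $(\mu/2,\mu/2)$.
Theorem~\ref{thm:mask} gives measures $M_0^i,M_1^i$ for each, which we take to be mutually
independent. Since $\E\Lambda^1=\E\Lambda^2+\E\Lambda^3$,
\begin{equation}\label{eq:final}
\begin{split}
 \Lambda^1+M_1^1+M_0^2+M_0^3\ &\approx\ \E\Lambda^1+M_0^1+M_0^2+M_0^3\\
 &\approx\ \Lambda^2+\Lambda^3+M_0^1+M_1^2+M_1^3 .
\end{split}
\end{equation}

For a general domain, choose a finite partition so fine that averaging the density of any
$p_v$ over the cells changes it by at most $n^{-2}$ in $L_1$. Carry out the construction on
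the cells, and spread the mass of each cell in proportion to $\mu$. Restoring the original
$p_v$ changes the laws of the samples by $O(1/n)$. So the two ends of \eqref{eq:final} are
still indistinguishable.

Normalize the two components at each end of \eqref{eq:final}. With probability $1-o(1)$,
the added mass is at most $\eta$ and $v'\ne v''$. In that case the first end consists of two
$\eta$-contaminations of the same $p_v$, and the last end consists of $\eta$-contaminations
of two different members. Each component has mass at least $1$ before normalization, so its
Poisson sample supplies $n_0$ independent draws with probability $1-o(1)$. The algorithm
therefore distinguishes the two ends with advantage at least $1/3-o(1)$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $p_1,\dots,p_N\in\cC$ be $2\eps$-separated. We may assume $N\ge3$. Truncate each density
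at $4B/\eta$. By $B$-boundedness this removes mass at most $\eta/4$, which we put back as a
multiple of $\mu$. The resulting distributions satisfy $\tilde p_v\le(5B/\eta)\mu$ and
$\|\tilde p_v-p_v\|_1\le\eta/2$.

Every $(\eta/4)$-contamination of $\tilde p_v$ is within $\eta$ of $p_v$. Two such
contaminations are at distance at most $\eta$ if their indices agree, and at least
$2\eps-2\eta\ge\eps$ otherwise. So a tolerant tester for $\cC$ solves the problem of
Theorem~\ref{thm:huber}, and
\[ \log N\le(40B/\eta^2)^C\,\Tol(\cC,\eps,\eta)^{1+\gamma}. \]
Since $40B/\eta^2\le(B/\eta)^3$ and $1/(1+\gamma)\ge1-\gamma$, the bound follows with $3C$ in
place of $C$.
\end{proof}

\appendix
\section*{Appendix}
\section{Proof of Corollary~\ref{cor:exp}}\label{app:exp}

In this appendix, norms of functions are taken with respect to $\mu$, and constants may
depend on $C_0$. Let $\alpha>0$ be a small constant. For $f\in V$ with $\|f\|_2\le\alpha$,
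\[ \|e^f-1-f\|_2\le\sum_{i\ge2}\frac{\|f\|_{2i}^i}{i!}
   \le\sum_{i\ge2}(2eC_0\alpha)^i=O(\alpha^2). \]
Since $f$ has mean zero, the normalized density is within $O(\alpha^2)$ of $1+f$ in
$L_2(\mu)$. In particular, these members of $\cC_V$ form a $2$-bounded family.

By comparing volumes, the ball of radius $\alpha$ in $V$ contains $2^k$ functions at
pairwise $L_2$ distance at least $\alpha/2$. H\"older's inequality
$\|f\|_2\le\|f\|_1^{1/3}\|f\|_4^{2/3}$ gives $\|f\|_1\ge\|f\|_2/(4C_0)^2$ on $V$. So the
corresponding distributions have pairwise $L_1$ distance at least
$\alpha/(32C_0^2)-O(\alpha^2)$. For small $\alpha$ this is at least a positive constant
$2\eps_0$. Theorem~\ref{thm:main} then gives a lower bound of $\Omega(k^{1-\gamma})$ for
every fixed $\gamma>0$.

For the upper bound, the set where one density of $\cC_V$ exceeds another is the positivity
set of a function in the span of $V$ and the constants. Such sets have VC dimension at most
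$k+1$. So the tester of Section~\ref{sec:alg}, run with $\mathcal N=\cC_V$, uses
$O(k/\eps^2)$ samples. \qed

\end{document}
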